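\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\def\nt{\noindent}
\def\si{\sigma}
\def\Si{\Sigma}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\pa{\partial}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\CPb{\overline{\bf CP}{}^2}

\begin{document}

\title[Smooth rigidity of four-orbifolds]{Real Seiberg-Witten invariants and smooth rigidity of four-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use real Seiberg-Witten theory to show that the rigidity theorems of
Bieberbach and Mostow have no smooth counterpart for 4-dimensional orbifolds.
A nonpositively curved 4-orbifold has infinitely many smooth structures if it
has an isolated singular point whose local group contains an element of order
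four. Examples include closed flat, real hyperbolic and complex hyperbolic
orbifolds.
\end{abstract}

\maketitle

\nt 2020 MS Classification: 57K41, 57R18, 57S17

\section{Introduction}\label{intro}

Tian and Wang \cite{tw} proposed counting the Seiberg-Witten solutions that are
fixed by an anti-linear lifting of an involution. Their setting was an almost
complex 4-manifold with a real structure. The theory was extended to smooth
involutions by Nakamura \cite{na}, Kato \cite{ka}, Konno, Miyazawa and Taniguchi
\cite{kmt}, and Li \cite{li}, and it turned out to see phenomena that the ordinary
invariants miss. Miyazawa \cite{mi} extracted from it an integer, the real degree,
and used it to find exotic projective planes in $S^4$. The degree has since
produced many exotic involutions \cite{ba, hkm, jt}, and an exotic diffeomorphism
of $S^4$ in the work of Kang, Park and Taniguchi \cite{kpt}.

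Here we apply it to locally symmetric spaces. By the theorems of Bieberbach and
Mostow, a closed flat or hyperbolic 4-orbifold is determined among orbifolds of
its geometry by its fundamental group. One would like to know whether the
geometric smooth structure is the only one. In high dimensions it need not be,
as Farrell and Jones \cite{fj} showed for hyperbolic manifolds. In dimension four,
exotic closed aspherical manifolds were obtained by Davis, Hayden, Huang, Ruberman
and Sunukjian \cite{dh}, and nonorientable ones by Baykur \cite{by}. These come from
the reflection group trick, which does not prescribe a geometry. Our main result
concerns the geometric spaces themselves (see Theorem \ref{main}).

\begin{thm}\label{A}
Let $\Ga$ be a discrete group of isometries of a complete, simply connected
4-manifold $H$ of nonpositive sectional curvature. Suppose that the orbifold
$O=H/\Ga$ has an isolated singular point whose local group contains an element of
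order four. Then there are smooth orbifolds $O=O_0,O_1,O_2,\dots$ that are all
homeomorphic as orbifolds and pairwise non-diffeomorphic. For $k\geq1$, $O_k$ has no
complete metric of nonpositive curvature.
\end{thm}

The simplest example is the quotient of the torus $\C^2/\Z[i]^2$ by multiplication
by $i$. In terms of group actions we obtain the following (see Theorem \ref{act} and
Subsection \ref{exa}).

\begin{thm}\label{B}
The 4-torus, and certain closed real hyperbolic and complex hyperbolic 4-manifolds
$M$, have an isometric $\Z_4$-action with the following property. There are
infinitely many smooth $\Z_4$-actions on manifolds $M_k$ homeomorphic to $M$ that are
topologically conjugate to it, no two being smoothly conjugate. The manifolds $M_k$
become standard after one blow-up, and the standard $M\#\CPb$ carries infinitely many
smooth $\Z_4$-actions that are topologically but not smoothly conjugate.
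\end{thm}

The proof has two steps. The first is local. We cut out a circle of order four near
the singular point and glue in a homology $S^1\times D^3$ of real degree three, chosen
so that its fundamental group collapses when the fourth power of the circle is killed.
Surgery of this kind along a circle goes back to Cappell and Shaneson \cite{cs1}.
The idea of combining a non-trivial degree with such a collapse is Miyazawa's; he kills
the square of a meridian. Satellite formulas for the degree are studied in
\cite{mpt, bm}, and 4-dimensional $s$-cobordisms of space forms in \cite{cs2, ks, ak, ch}.
We need the fourth power because the degree requires a real spin$^c$ structure, which
exists on the double cover ${\bf RP}^3\to L(4,1)$ but not on $S^3\to{\bf RP}^3$.

The second step is to detect the change. We do not use an invariant of $O$ or of a
finite cover, since their topology is arbitrary and no non-vanishing theorem is
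available. Instead we pass to the non-compact cover belonging to a cyclic group of
order four, and use divisibility of the degree to attach an integer to it. This is in
the spirit of the end invariants used for exotic $\R^4$'s, such as Gadgil's \cite{ga}.

The method needs torsion, and it does not produce an exotic structure on the
{\em manifold} $T^4$ or on a hyperbolic manifold. The manifolds $M_k$ are connected
sums of $M$ with copies of one homotopy 4-sphere. We show that this sphere is a Gluck
twist of $S^4$, but we do not decide whether it is standard.

Section \ref{deg} collects the properties of the real degree that we use. In Section
\ref{hom} we construct the homology $S^1\times S^3$ and prove the collapse. In Section
\ref{cob} we insert it into a spherical space form times an interval, and compute the
homeomorphism type and the degree of the result. Section \ref{orb} defines the invariant
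of a singular point and proves the two theorems.

\section{Real structures and the real degree}\label{deg}

\subsection{Real spin$^c$ structures}
Manifolds are smooth and oriented unless stated otherwise. An involution $\si$ preserves
the orientation, and its fixed set is empty or of codimension two. We write $H^*(Z)^-$
for the $(-1)$-eigenspace of $\si^*$ on $H^*(Z;\R)$. A {\em real spin$^c$ structure} is a
spin$^c$ structure with an anti-linear involutive lifting of $\si$ to the spinor bundle,
compatible with Clifford multiplication \cite{tw}. We use two standard facts.

\smallskip
(R1) If $\si$ is free, the real spin$^c$ structures, when there are any, form a torsor
over $H^2(Z/\si;\wt\Z)$. Here $\wt\Z$ is the local system of the double cover \cite{na}.

(R2) Let $Z$ be simply connected and spin, and let $\si$ have fixed points. Then a spin
lifting of $\si$ has order four, and its composite with the quaternionic structure is a
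real structure \cite{ka}. If $H^2(Z)^-=0$, this is the only real spin$^c$ structure.
Indeed $c_1$ must vanish, and the lifting is unique because $H^1(Z;\Z)=0$ \cite{li}.

\begin{df}
A closed connected 4-manifold $Z$ with an involution and a real spin$^c$ structure is
{\em admissible} if $H^*(Z)^-=0$ and the signature of $Z$ is zero.
\end{df}

Let $Z$ be admissible and choose an invariant metric. The class $c_1$ is anti-invariant,
hence torsion, so the real Dirac operator has index zero. The operator $d^*\oplus d^+$ is
an isomorphism on anti-invariant 1-forms. The real Seiberg-Witten map, with the Coulomb
gauge condition included, therefore has a finite dimensional approximation between spheres
of equal dimension \cite{bf, mi}. The absolute value of its degree is independent of the
metric. This is the {\em real degree} $\deg Z$.

\begin{lem}\label{odd}
The integer $\deg Z$ is odd. It equals $1$ if $Z$ has an invariant metric of positive
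scalar curvature.
\end{lem}

\nt{\bf Proof}. The map commutes with the action of $-1$ on spinors. On the fixed subspace,
where the spinor vanishes, it is a linear isomorphism. By Smith theory its degree is odd.
If the scalar curvature is positive, the Weitzenb\"ock formula shows that the only zero is
the reducible one and that the linearization there is invertible. \qed

\subsection{Gluing}
A {\em neck} is one of the following 3-manifolds with a free involution and its standard
metric:
\begin{itemize}
\item[(a)] ${\bf RP}^3=S^3/\pm1$, with the involution induced by multiplication by $i$;
\item[(b)] $S^1\times S^2$, with the half turn of the first factor;
\item[(c)] $S^3\sqcup S^3$, with the involution exchanging the components.
\end{itemize}
Each neck $Y$ has positive scalar curvature and $H^1(Y)^-=0$. In each case
$H^2(Y/\si;\wt\Z)=0$, so by (R1) real spin$^c$ structures on two pieces can always be glued
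along a neck.

Let $A$ be a compact 4-manifold with involution and real spin$^c$ structure. Assume that
$\pa A$ is a neck, $A/\si$ is connected and $H^1(A)^-=0$. The real Floer homotopy type of a
neck is a sphere, by positivity of the scalar curvature. So the relative real Bauer-Furuta
invariant of $A$ is an element $\Psi(A)$ of a stable stem $\pi_{n(A)}^s$, defined up to sign.
Here $n(A)$ is the index of the linearized problem. For necks, Miyazawa's gluing theorem
\cite[Section 2.3]{mi} reads as follows.

\begin{thm}[Miyazawa]\label{glue}
Let an admissible $Z$ be the union of two such pieces $A,B$ along their common boundary,
with $A$ connected. Then $n(A)+n(B)=0$, and the real Bauer-Furuta invariant of $Z$ is
$\pm\Psi(A)\Psi(B)$.
\end{thm}

The hypothesis $H^1(A)^-=H^1(B)^-=0$ is automatic here, by the Mayer-Vietoris sequence.
Since $\deg Z\neq0$, neither factor lies in a negative stem, so $n(A)=n(B)=0$. Thus
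$\Psi(A)$ and $\Psi(B)$ are integers. Writing $\deg A$ and $\deg B$ for their absolute values,
we have
\begin{equation}\label{prod}
\deg Z=\deg A\cdot\deg B .
\end{equation}

\subsection{Pieces of degree one}
Let $L=S^3/\langle i\rangle$, and let $D$ be the disk bundle of degree $-4$ over ${\bf CP}^1$.
Then $D$ is the resolution of the cone on $L$. Its double cover $\wt D$, branched along the zero
section, is the disk bundle of degree $-2$, with $\si=-1$ on the fibers. The boundary of $\wt D$
is the neck (a).

\begin{lem}\label{one}
The following pieces have degree one, with either orientation:

(i) $\wt D$;

(ii) $S^1\times D^3$ and $D^2\times S^2$, with the half turn of the first factor;

(iii) two copies of a homotopy 4-ball, exchanged by $\si$.
\end{lem}

\nt{\bf Proof}. The double of $\wt D$ is an $S^2$-bundle over $S^2$ on which $\si$ rotates the
fibers. The union of the pieces in (ii) is $S^4$ with a rotation. Both manifolds are admissible
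and have invariant metrics of positive scalar curvature. So (i) and (ii) follow from Lemma
\ref{odd} and (\ref{prod}).

In (iii), a real configuration is an arbitrary configuration on one copy. Hence $\Psi$ is the
ordinary relative Bauer-Furuta invariant of the homotopy ball with its circle action forgotten.
That invariant is an $S^1$-equivariant self-map of a representation sphere, of degree $\pm1$ on
the fixed set. Such a map has degree $\pm1$; compare \cite{bf}. \qed

\section{A homology $S^1\times S^3$ of degree three}\label{hom}

\subsection{The construction}
Let $F$ be a torus with one boundary component, viewed as the double cover of a disk branched at
three points. Let $\psi:F\to F$ be the lift of the braid $\beta=\si_1\si_2^{-1}$ that is the
identity on $\pa F$. The mapping torus $E$ of $\psi$ is the exterior of the figure-eight knot.
Denote its meridian by $m$ and its longitude by $l=\pa F$.

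The covering involution of $F$ commutes with $\psi$, so it defines an involution $\iota$ of $E$. On
$\pa E$ it is the translation by half of $l$. Let $Y$ be the Dehn filling of $E$ along $ml$, an
integral homology sphere. The involution $\iota$ extends freely over the filling solid torus. Define
$$X=\mbox{the mapping torus of }\iota:Y\to Y .$$
This is a homology $S^1\times S^3$. Its double cover $\wt X$ is $S^1\times Y$, with the free involution
(half turn)$\,\times\,\iota$. We have $H^*(\wt X)^-=0$ and $H^2(X;\wt\Z)=0$, so there is at most one
real spin$^c$ structure. Reversing the base circle gives an orientation reversing diffeomorphism of $X$.

\begin{pro}\label{three}
With either orientation, $\wt X$ is admissible and $\deg\wt X=3$.
\end{pro}

\nt{\bf Proof}. The quotient $E/\iota$ is a solid torus containing the closure of $\beta$, and $l$
covers the boundary of its meridian disk twice. Filling along the image of $ml$ therefore gives $S^3$,
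and inserts two full twists into the braid. Up to mirror image, the branch knot $K$ of $Y\to S^3$ is the
closure of
$$(\si_1\si_2)^6\si_2^{-1}\si_1=(\si_1\si_2)^5\si_1^2 .$$
This is the $(-2,3,7)$-pretzel knot, in its usual form as a twisted torus knot.

Let $S\subset S^4$ be the 2-twist spin of $K$. By Zeeman \cite{ze}, surgery on $S$ yields the mapping
torus of the covering involution of $Y$, which is $X$. Miyazawa \cite[Section 4]{mi} proves that for the
$(-2,3,7)$-pretzel knot, the double cover $Z$ of $S^4$ branched along $S$, with its real spin structure,
has degree $3$. Now $\wt X$ is obtained from $Z$ by replacing $D^2\times S^2$ with $S^1\times D^3$. So
$\wt X$ has a real spin$^c$ structure, and $\deg\wt X=\deg Z$ by (\ref{prod}) and Lemma \ref{one}(ii). \qed

\subsection{The collapse}
Let $N\subset X$ be the mapping torus of $\iota|_E$. It is an $F$-bundle over the torus. The suspension
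flow of $\iota$ is a circle action on $N$, so the class $s$ of a generic orbit is central in $\pi_1N$.

Follow the flow once around the base, starting from a point of $\pa F$, and return along half of $\pa F$.
This gives a curve $u\subset\pa N$. The classes $m,l,u$ form a basis of $\pi_1(\pa N)=\Z^3$, and with a
suitable choice of the half of $\pa F$,
$$u^2=sl .$$
The group $\pi_1N$ is generated by $m$, $u$ and the normal subgroup $\pi_1F$, on which $m$ acts by $\psi_*$.
The group $\pi_1X$ is the quotient of $\pi_1N$ by the relation $ml=1$. The curve $u$ generates $H_1(X;\Z)$.

\begin{pro}\label{coll}
The quotient of $\pi_1X$ by the relation $u^4=1$ is cyclic of order four, generated by $u$.
\end{pro}

\nt{\bf Proof}. Let $Q$ be the image of $\pi_1F$ in the quotient. From $u^4=s^2l^2$ we see that $l^2$ becomes
central, and hence so does $m^2=l^{-2}$. Therefore $x=\psi_*^2(x)$ in $Q$ for all $x\in\pi_1F$.

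These relations present the fundamental group of the open book with page $F$ and monodromy $\psi^2$. That open
book is the double branched cover of the figure-eight knot, the lens space $L(5,2)$. So $Q$ is abelian. Since
$l$ is a commutator in $\pi_1F$, we get $l=1$, and then $m=1$.

Now $x=\psi_*(x)$ in $Q$ for all $x$. These relations present $\pi_1S^3$, so $Q$ is trivial. The quotient is
thus generated by $u$. It maps onto $H_1(X;\Z)/4=\Z_4$, which finishes the proof. \qed

\smallskip
Let $X^\circ$ be the complement of an open tubular neighborhood of $u$, and fix an identification
$\pa X^\circ=S^1\times S^2$. The generator of $H^1(X^\circ;\Z)$ gives a map
\begin{equation}\label{cmap}
c:X^\circ\longrightarrow S^1\times D^3
\end{equation}
that is the identity on the boundary. The cyclic covers of $X$ of degrees two and four are both $S^1\times Y$.
Hence $c$ is a homology equivalence with coefficients in $\Z[\Z_2]$ and in $\Z[\Z_4]$. In particular the double
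cover $\wt X^\circ$ has only one real spin$^c$ structure, by (R1). By Proposition \ref{three}, Lemma \ref{one}(ii)
and (\ref{prod}),
\begin{equation}\label{dthree}
\deg\wt X^\circ=3 \quad\mbox{for either orientation.}
\end{equation}

\subsection{The fourfold cover}
The preimage of $u$ in the fourfold cyclic cover $X_4=S^1\times Y$ is a single circle $\wt u$. Surgery on $\wt u$,
with either framing, gives a homotopy 4-sphere. Indeed it is simply connected by Proposition \ref{coll}, and its
Euler characteristic is $2$.

\begin{pro}\label{gluck}
For one of the two framings this homotopy sphere is $S^4$. Consequently the homotopy sphere $\Si$ given by either
framing satisfies $\pm\Si\,\#\,\CPb\cong\CPb$.
\end{pro}

\nt{\bf Proof}. Write $t=s^2$ for the class of the first factor of $X_4$. Then $\wt u=tl^2$, which is homotopic, hence
isotopic, to $v=tm^{-2}$. The manifold $X_4$ is obtained from $S^1\times E$ by attaching $T^2\times D^2$ with meridian
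$ml$. The classes $ml$, $v$, $m$ form a basis of $H_1(S^1\times\pa E;\Z)$.

Surgery on $T^2\times D^2$ along a circle parallel to $v$, with the product framing, gives the regular neighborhood of a
Montesinos twin \cite{mo}. The classes $ml$ and $v$ are the meridians of its two spheres, and the neighborhood is symmetric
in the two spheres. So the same closed manifold is obtained by first filling $S^1\times E$ with meridian $v$, and then
doing surgery along $ml$.

The filling $X'$ with meridian $tm^{-2}$ is the mapping torus of the covering involution of $L(5,2)$. It is the result of
surgery on the 2-twist spun figure-eight knot, whose meridian is $m$. In $\pi_1X'$ the element $l$ is a commutator in the
abelian group $\pi_1L(5,2)$, so $ml$ is isotopic to $m$. Surgery along $m$ gives $S^4$ or the Gluck twist on this twist spun
knot, and the latter is also $S^4$ by Gordon \cite{go}.

For the last statement, the two framings of a circle become isotopic after connected sum with ${\bf CP}^2$ or $\CPb$, by
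sliding the circle over the sphere of odd square. \qed

\section{Cobordisms of spherical space forms}\label{cob}

Let $G\subset SO(4)$ be a finite group acting freely on $S^3$ and containing an element $g$ of order four. Put $P=S^3/G$, and
let $\ga$ be a circle in the interior of $P\times I$ representing $g$. Replace a tubular neighborhood $\nu\cong S^1\times D^3$
of $\ga$ by $X^\circ$:
$$V=(P\times I\setminus\mbox{int}\,\nu)\cup_{S^1\times S^2}X^\circ .$$
The map (\ref{cmap}), extended by the identity, gives $f:V\to P\times I$. We write $V^n$ for $n$ copies of $V$ stacked end to end.

\subsection{The homeomorphism type}

\begin{pro}\label{top}
The map $f$ is a simple homotopy equivalence. There is an integer $r\geq1$ such that $V^r$ is homeomorphic to $P\times I$ by a
homeomorphism that is the identity on the boundary.
\end{pro}

\nt{\bf Proof}. By van Kampen's theorem, $\pi_1V$ is the free product of $G$ and $\pi_1X$ with the relation $u=g$. This relation
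implies $u^4=1$, so by Proposition \ref{coll} the map $f$ is an isomorphism on $\pi_1$.

By excision, the $\Z[G]$-chain complex of the mapping cone of $f$ is induced from that of $c$ through
$\Z\to\langle g\rangle\subset G$. It is already acyclic over $\Z[\langle g\rangle]$. So $f$ is a homotopy equivalence, and its
torsion is induced from $\mbox{Wh}(\Z_4)=0$.

The map $f$ is a homeomorphism over the complement of $\nu$. Its topological normal invariant therefore comes from
$$[\nu,\pa\nu;G/TOP]\cong H^2(\nu,\pa\nu;\Z_2)\oplus H^4(\nu,\pa\nu;\Z)=0\oplus\Z .$$
The last summand is detected by the difference of signatures, which vanishes for a homotopy equivalence. So $f$ is normally
cobordant to the identity, relative to the boundary.

A normal cobordism has a surgery obstruction in $L_5^s(\Z[G])$, and this group is finite \cite{wa}. Let $r$ be its exponent.
Stacking $r$ copies of the normal cobordism in the $I$ direction gives a normal cobordism from $V^r$ to $P\times I$ with zero
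obstruction. Surgery turns it into a 5-dimensional $s$-cobordism that is a product on the boundary. Since $G$ is finite, this
$s$-cobordism is topologically a product \cite[Theorem 7.1A]{fq}. \qed

\subsection{The degree of a cobordism}
A {\em lens cobordism} is a smooth cobordism $W$ from $L$ to $L$ that admits a homotopy equivalence to $L\times I$ restricting to
the identity on the boundary. Let $\wh W$ be the double cover of $D\cup W\cup(-D)$ branched along the two zero sections. It is
equivariantly homotopy equivalent to the double of $\wt D$. Thus $\wh W$ is simply connected and spin, its signature is zero, and
$\si$ acts trivially on its cohomology. By (R2) it is admissible in exactly one way. Define
$$d(W)=\deg\wh W .$$

\begin{lem}\label{dw}
(i) $d(W)$ is odd, and $d(L\times I)=1$.

(ii) $d(W)$ is the degree of the branched double cover of $D\cup W$, and also that of $W\cup(-D)$.

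(iii) $d(W\cup W')=d(W)\,d(W')$.

(iv) $d(W\#\Si')=d(W)$ for every homotopy 4-sphere $\Si'$.
\end{lem}

\nt{\bf Proof}. Part (i) is Lemma \ref{odd}. For (ii), cut $\wh W$ along the preimage of either end of $W$, and use (\ref{prod})
and Lemma \ref{one}(i). For (iii), cut along the middle copy of ${\bf RP}^3$ and use (ii). For (iv), cut along the preimage of the
connected sum sphere and use Lemma \ref{one}(iii). \qed

\smallskip
Let $C\subset G$ be a cyclic subgroup of order four. The square of a generator acts freely on $S^3$, so it is $-1$, and the generator
is a complex structure on $\R^4$. Using this complex structure we identify $S^3/C$ with $L$, orientation included. Let $V_C$ be the
cover of $V$ corresponding to $C$. By Proposition \ref{top} it is a lens cobordism.

\begin{pro}\label{big}
For $C=\langle g\rangle$ we have $d(V_C)\geq3$.
\end{pro}

\nt{\bf Proof}. The circle $\ga$ has a closed lift in $L\times I$, and this lift generates $\pi_1L$. So $V_C$ contains a copy of
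$X^\circ$ on which the double cover is non-trivial. Let $W$ be obtained from $V_C$ by replacing this one copy with $S^1\times D^3$.

The homotopy equivalence $V_C\to L\times I$ factors as $V_C\to W\to L\times I$, with both maps of degree one. Maps of degree one are
onto on $\pi_1$ and on homology with local coefficients. So both maps are homotopy equivalences, and $W$ is a lens cobordism.

Write $\wh{V}_C=A\cup\wt X^\circ$ and $\wh W=A\cup(S^1\times D^3)$. The real spin$^c$ structure on $A$ coming from $\wh V_C$ extends over
$S^1\times D^3$, and by uniqueness the extension is the structure of $\wh W$. Now (\ref{prod}), (\ref{dthree}) and Lemma \ref{one}(ii) give
$$d(V_C)=3\deg A=3\,d(W).$$
Finally $d(W)\neq0$ by Lemma \ref{dw}(i). \qed

\section{Nonpositively curved orbifolds}\label{orb}

Let $O=H/\Ga$ be as in Theorem \ref{A}, and let $p$ be the given singular point. Since $p$ is isolated, its local group $G$ acts freely on
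the unit sphere. A small closed ball around $p$ is a cone on $P=S^3/G$ and contains no other singular point.

Define $O_k$ by replacing a collar $P\times I$ inside this cone with $V^{rk}$, where $r$ is as in Proposition \ref{top}. That proposition
gives a homeomorphism $O_k\to O$ which is the identity outside the collar. In particular it is an isomorphism of topological orbifolds.

The universal orbifold cover $H_k$ of $O_k$ is a smooth manifold with a smooth action of $\Ga$. It is obtained from $H$ by replacing disjoint
balls, centered at the points over $p$, with homotopy balls.

\subsection{An invariant of singular points}
A {\em special pair} $(x,C)$ in $H_k$ consists of a point $x$ and a cyclic subgroup $C\subset\Ga$ of order four that fixes $x$ and acts freely
on $T_xH_k\setminus0$. The modification is made away from the singular set, so the special pairs of $H_k$ and of $H$ are the same.

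The exponential map at $x$ identifies the action of $C$ on $H$ with the linear action of $\langle i\rangle$ on $\C^2$. Hence $x$ is the only point
of $H_k$ with non-trivial stabilizer in $C$. Let $U_k(x,C)$ be the smooth manifold obtained from $H_k/C$ by replacing a small cone around $x$ with $D$.
It contains a distinguished sphere $R$ of square $-4$, the zero section of $D$. Set
$$
\delta_k(x,C)=\begin{cases} d(V_C)^{rk}&\mbox{if $x$ lies over $p$},\\ 1&\mbox{otherwise.}\end{cases}
$$
In the first case we regard $C$ as a subgroup of $G$ through the stabilizer of $x$.

\begin{lem}\label{exh}
The manifold $U_k(x,C)$ is the increasing union of compact submanifolds $D\cup W_j$, where each $W_j$ is a lens cobordism with $d(W_j)=\delta_k(x,C)$.
\end{lem}

\nt{\bf Proof}. For $k=0$ the manifold is $D\cup(L\times[0,\infty))$. For general $k$ there are two changes. If $x$ lies over $p$, the cobordism
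$(V_C)^{rk}$ is inserted next to $D$. The modified balls centered at the other points over $p$ are permuted freely by $C$. In the quotient they amount
to connected sums with homotopy spheres at a closed discrete set of points.

Choose levels $L\times\{t_j\}$, with $t_j\to\infty$, that miss these points, and shrink the summing balls so that they miss the levels. The part $W_j$
below the $j$th level is a connected sum of finitely many homotopy spheres with $(V_C)^{rk}$ or with $L\times I$. Now apply Lemma \ref{dw}. \qed

\begin{pro}\label{inv}
If there is a diffeomorphism $U_k(x,C)\to U_n(x',C')$ carrying the distinguished sphere $R$ to the distinguished sphere $R'$, then
$\delta_k(x,C)=\delta_n(x',C')$.
\end{pro}

\nt{\bf Proof}. The diffeomorphism preserves orientation, since both spheres have square $-4$. The complements of the spheres have fundamental group
$\Z_4$, so it lifts to the double covers branched along them.

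Take a member $D\cup W$ of the first exhaustion in Lemma \ref{exh}. Its image lies in the interior of a member $D\cup W'$ of the second. Thus the branched
double cover $A$ of $D\cup W$ embeds equivariantly in $\wh{W'}$, with boundary a neck of type (a). The manifold $A$ is simply connected and spin, with
$H^2(A)^-=0$. By (R2), the real spin$^c$ structure that it inherits from $\wh{W'}$ is the one used to define $d(W)$.

Let $B$ be the closure of the complement of $A$. By (\ref{prod}) and Lemma \ref{dw}(ii),
$$d(W')=d(W)\cdot\deg B .$$
So $\delta_k(x,C)$ divides $\delta_n(x',C')$. The inverse diffeomorphism gives the opposite divisibility. \qed

\smallskip
We can now prove Theorem \ref{A}.

\begin{thm}\label{main}
The orbifolds $O_k$, $k\geq0$, are pairwise non-diffeomorphic. For $k\geq1$, $O_k$ has no complete metric of nonpositive sectional curvature.
\end{thm}

\nt{\bf Proof}. An orbifold diffeomorphism $O_k\to O_n$ lifts to a diffeomorphism $\Phi:H_k\to H_n$ that is equivariant with respect to an automorphism
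of $\Ga$. It induces a bijection $(x,C)\mapsto(x',C')$ between special pairs.

Fix one pair. After a $C$-equivariant isotopy supported near $x$, we may assume that $\Phi$ is linear near $x$. This linear map conjugates
$\langle i\rangle$ to itself, so it is complex linear or anti-linear. In both cases it lifts to the resolutions. We obtain a diffeomorphism
$U_k(x,C)\to U_n(x',C')$ preserving the distinguished spheres, and Proposition \ref{inv} gives $\delta_k(x,C)=\delta_n(x',C')$.

Let $e$ be the largest of the numbers $d(V_C)$, as $C$ runs over the cyclic subgroups of order four in $G$. The maximum of $\delta_k$ over all special
pairs is $e^{rk}$, so $e^{rk}=e^{rn}$. By Proposition \ref{big} we have $e\geq3$. Hence $k=n$.

Suppose that $O_k$ has a complete metric of nonpositive curvature. By the Cartan-Hadamard theorem, each $U_k(x,C)$ is then diffeomorphic to
$D\cup(L\times[0,\infty))=U_0(x,C)$, with the spheres corresponding. Proposition \ref{inv} gives $e^{rk}=1$, so $k=0$. \qed

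\subsection{Finite group actions}
Let $M$ be a closed 4-manifold of nonpositive curvature with an isometric $\Z_4$-action. Suppose that $p\in M$ is a fixed point at which a generator acts
as multiplication by $i$, and orient $M$ accordingly. Apply the construction to $O=M/\Z_4$. Let $M_k\to O_k$ be the corresponding fourfold cover, and let
$M_k'$ be its equivariant blow-up at $p$.

\begin{thm}\label{act}
The $\Z_4$-manifolds $M_k$ are equivariantly homeomorphic to $M$, and no two are equivariantly diffeomorphic, even up to an automorphism of $\Z_4$. The
same holds for the $M_k'$, with $M_0'$ in place of $M$. Every $M_k'$ is diffeomorphic to $M\#\CPb$.
\end{thm}

\nt{\bf Proof}. The assertions about $M_k$ follow from Proposition \ref{top} and Theorem \ref{main}. The homeomorphisms are the identity near $p$, so they
lift to the blow-ups.

Consider an equivariant diffeomorphism $M_k'\to M_n'$. Apart from the exceptional sphere, every fixed surface is totally geodesic in $M$, hence aspherical.
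So the diffeomorphism preserves the exceptional sphere. Every diffeomorphism of $S^2$ is isotopic to an isometry, and every map $S^2\to U(1)$ is
null-homotopic. After an equivariant isotopy, the diffeomorphism is therefore induced near the sphere by a unitary or anti-unitary map of $\C^2$. It then
descends to $M_k\to M_n$, which forces $k=n$.

Finally, the preimage of $\ga$ in $S^3\times I$ is a single circle, which is unknotted. So the universal cover of $V$ is the connected sum of $S^3\times I$
with a homotopy sphere $\pm\Si$ from Proposition \ref{gluck}. Thus $M_k$ is the connected sum of $M$ with $rk$ such spheres, and by that proposition one
copy of $\CPb$ absorbs them all. \qed

\subsection{Examples}\label{exa}
The following actions satisfy the hypothesis of Theorem \ref{act}. This completes the proof of Theorem \ref{B}.

\smallskip
(1) {\em Flat.} Take $M=\C^2/\Z[i]^2$, with the action generated by $i$.

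\smallskip
(2) {\em Real hyperbolic.} Consider the form $x_1^2+\cdots+x_4^2-\sqrt2\,x_5^2$. Its automorphisms over $\Z[\sqrt2]$ that lie in $SO_0(4,1)$ form a
cocompact lattice. The lattice contains the element $g$ that rotates both the $(x_1,x_2)$-plane and the $(x_3,x_4)$-plane by a right angle. Choose a
torsion-free normal subgroup $\Lambda$ of finite index, and put $M={\bf H}^4/\Lambda$. Then $g$ induces an isometry of order four, with a fixed point of the
required type.

\smallskip
(3) {\em Complex hyperbolic.} Argue as in (2) with the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over $\Z[\sqrt2,i]$ and $g=\mbox{diag}(i,i,1)$.

\smallskip
(4) {\em Products of surfaces.} The genus two curve $y^2=x^5-x$ has the automorphism $(x,y)\mapsto(-x,iy)$. Take the diagonal action on the product of two
copies.

\medskip
\nt{\bf Remark.} Example (1) gives infinitely many proper, cocompact smooth actions of the crystallographic group $\Z^4\rtimes\Z_4$ on manifolds homeomorphic
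to $\R^4$. All of them are topologically conjugate to the affine action, and no two are smoothly conjugate. Example (2) gives the same for a cocompact
lattice in $SO_0(4,1)$.

\end{document}
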